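# Scalar Sobolev majorants for the symmetric gradient

Claude

*Autonomous unpublished manuscript*

**Abstract.** Breit and Cianchi proved that the symmetric gradient and the full gradient support the same Sobolev embeddings between rearrangement-invariant spaces. We remove every assumption on the target except monotonicity. The reason is that a vector field $u$ is pointwise dominated by a scalar function whose gradient is controlled by the symmetric gradient of $u$ in all rearrangement-invariant norms at once, including $L^1$. The main step is the Meyers–Ziemer inequality for the symmetric gradient. It answers a problem posed by Spector for this operator in every dimension, and for all $\mathbb C$-elliptic operators in the plane. We also deduce the conjecture that $\mathcal H^{n-1}(S_u\setminus J_u)=0$ for functions of bounded deformation.

## 1. Introduction

Throughout, $n\ge2$, balls are open, and $\varepsilon u=\frac12(\nabla u+\nabla u^T)$. We write $f\prec g$ if the decreasing rearrangements satisfy $\int_0^sf^*\le\int_0^sg^*$ for all $s>0$. This implies $\|f\|_X\le\|g\|_X$ in every rearrangement-invariant (r.i.) space $X$. The space $E^1X$ consists of the vector fields with $u,\varepsilon u\in X$, and $W^1X$ of the scalar functions with $w,\nabla w\in X$. Both carry the sum norm.

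### Previous results

Korn's inequality fails in $L^1$ and $L^\infty$. Nevertheless, Breit and Cianchi [BC, Theorems 8.1 and 8.7] proved that, for r.i. spaces $X,Y$ over Lebesgue measure, $\|u\|_Y\le c\|\varepsilon u\|_X$ holds if and only if the same inequality holds for the full gradient. Breit, Cianchi and Spector [BCS] extended this to elliptic canceling operators, with the same class of targets.

For other measures, Gmeineder, Raiţă and Van Schaftingen [GRV] proved
$$\|u\|_{L^{d/(n-1)}(\mu)}\le C\|\varepsilon u\|_{L^1}\qquad\text{if }\mu(B(x,r))\le r^d\text{ for all balls},\quad n-1<d\le n.$$
Their result holds for all elliptic canceling operators, and they showed that the endpoint $d=n-1$ requires more of the operator.

For the gradient, this endpoint is the theorem of Maz'ya and Meyers–Ziemer [Ma, MZ]. A version with a maximal function is in [BMOPR, Theorem 2.1]. For $\varepsilon$, the endpoint was known for special measures, such as surface measure on Lipschitz and certain rougher boundaries [T, DG] and $|x|^{-1}dx$ [BV]. Spector [S, Open Problem 7.5] asked whether it holds for all measures of growth $n-1$ and all first-order $\mathbb C$-elliptic operators. To my knowledge this was open even for $\varepsilon$ in the plane.

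A related question concerns the space $BD$ of integrable fields whose distributional symmetric gradient $Eu$ is a finite measure. Let $S_u$ be the set of points where $u$ has no approximate limit in the $L^1$ sense, and let $J_u$ be the jump set. Ambrosio, Coscia and Dal Maso [ACD] proved that $|Ev|(S_u\setminus J_u)=0$ for all $u,v\in BD$. The stronger assertion $\mathcal H^{n-1}(S_u\setminus J_u)=0$ is Conjecture 1.3 in the survey [DR].

### New results

A bounded domain $\Omega$ is a *John domain* if there are $x_0\in\Omega$ and $c>0$ such that each $x\in\Omega$ is joined to $x_0$ by a curve in $\Omega$ whose points $y$ satisfy $\operatorname{dist}(y,\partial\Omega)\ge c|y-x|$. Bounded connected $(\varepsilon,\delta)$-domains, as used in [BC], are John domains.

**Theorem 1 (scalar majorants).**

(a) *Let $u\in E^1L^1(\mathbb R^n)$ vanish outside a ball $B$. There is $w\in W^{1,1}(\mathbb R^n)$, vanishing outside $CB$, such that*
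$$|u|\le w\ \text{ a.e.},\qquad |\nabla w|\prec C|\varepsilon u|,\qquad C=C(n).$$

(b) *Let $\Omega$ be a John domain and $u\in E^1L^1(\Omega)$. There are a rigid displacement $P$ and a function $w\in W^{1,1}(\mathbb R^n)$, supported in a ball depending only on $\Omega$, such that*
$$|u-P|\le w\ \text{ a.e. in }\Omega,\qquad |\nabla w|\prec C|\varepsilon u|\chi_\Omega,\qquad \|P\|_{L^\infty(\Omega)}\le C\|u\|_{L^1(\Omega)},$$
*with $C=C(\Omega)$.*

Call a functional $\mathcal Y$, from nonnegative measurable functions to $[0,\infty]$, *monotone* if $f\le g$ a.e. implies $\mathcal Y(f)\le\mathcal Y(g)$.

**Theorem 2 (arbitrary monotone targets).** *Let $X$ be an r.i. space and $\mathcal Y$ a monotone functional.*

(a) *On $\mathbb R^n$, the inequality $\mathcal Y(|u|)\le c_1\|\varepsilon u\|_X$ holds for all compactly supported $u\in E^1X$ if and only if $\mathcal Y(|w|)\le c_2\|\nabla w\|_X$ holds for all compactly supported $w\in W^1X$. The best constants satisfy $c_2\le c_1\le C(n)c_2$.*

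(b) *On a John domain $\Omega$, the inequality $\mathcal Y(|u|)\le c_1\|u\|_{E^1X(\Omega)}$ holds for all $u$ if and only if $\mathcal Y(|w|)\le c_2\|w\|_{W^1X(\Omega)}$ holds for all $w$. The best constants satisfy $c_2\le c_1\le C(\Omega)c_2$.*

In [BC], $\mathcal Y$ is an r.i. norm over Lebesgue measure. Theorem 2 also allows weighted, mixed, Morrey and variable-exponent norms. Moreover, the representative
$$f^\sharp(x)=\limsup_{r\to0}\frac1{|B(x,r)\cap\Omega|}\int_{B(x,r)\cap\Omega}f,\qquad x\in\overline\Omega,$$
depends monotonically on $f$. So $\mathcal Y(f)$ may be a function norm of $f^\sharp$ over any Borel measure on $\overline\Omega$, or a Choquet integral of $f^\sharp$ with respect to any capacity or Hausdorff content.

The key inequality is no harder to prove for symmetric tensors. For $m\ge0$, let $V_m$ be the space of real homogeneous polynomials $\xi\mapsto a[\xi]$ of degree $m$ on $\mathbb R^n$, with norm $|a|=\max_{|\xi|=1}|a[\xi]|$. For $u:\mathbb R^n\to V_m$ define $\mathbb Du:\mathbb R^n\to V_{m+1}$ by
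$$\mathbb Du(x)[\xi]=\sum_j\xi_j\,\partial_ju(x)[\xi].$$
For $m=1$ we have $\mathbb Du[\xi]=\xi\cdot(\varepsilon u)\xi$. For a measure $\mu$ put
$$M\mu(z)=\sup_{r>0}r^{1-n}\mu(B(z,r)).$$

**Theorem 3 (Meyers–Ziemer inequality).** *For every nonnegative Radon measure $\mu$ and every $u\in C^1_c(\mathbb R^n;V_m)$,*
$$\int|u|\,d\mu\le C(n,m)\int|\mathbb Du|\,M\mu\,dx.\tag{1}$$
*In particular, $\int|u|\,d\mu\le C\|\varepsilon u\|_{L^1}$ for vector fields whenever $\mu(B(x,r))\le r^{n-1}$ for all balls.*

A homogeneous operator $A$ with real constant coefficients is *$\mathbb C$-elliptic* if its symbol $A(\zeta)$ is injective for every $\zeta\in\mathbb C^n\setminus\{0\}$.

**Corollary 4.** *If $A$ is $\mathbb C$-elliptic of order $k\ge1$ on $\mathbb R^2$, then $\int|\nabla^{k-1}u|\,d\mu\le C_A\int|Au|\,M\mu\,dx$ for all $u\in C_c^\infty$ and all nonnegative Radon measures $\mu$.*

**Theorem 5.** *If $\Omega\subset\mathbb R^n$ is open and $u\in BD_{\rm loc}(\Omega)$, then $\mathcal H^{n-1}(S_u\setminus J_u)=0$.*

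Spector's problem for general $\mathbb C$-elliptic operators in dimension $n\geq3$ is not settled here.

### Method

The scalar proof of (1) uses the coarea formula, which is unavailable for $\varepsilon$. We instead count level crossings of $u\cdot\xi$ on lines of direction $\xi$. The difficulty is that one crossing could be counted at infinitely many scales. We avoid this by stopping only at scales where $u$ has left its previous range, which traps each relevant crossing in an excursion of controlled length. A small set of overloaded lines is then discarded.

Slicing, and the recovery of a rigid motion from finitely many good points, are familiar from [K, ACD, CCF]. The stopping time is of the type used in local oscillation formulas [L].

In Sections 2–4, constants depend only on $n$ and $m$ unless stated otherwise.

## 2. Polynomials and rigidity

**Lemma 6.** *Let $D$ be a ball or a product of balls, and let $\theta>0$. There is $\tau>0$, depending only on $\theta$, $k$ and the dimensions, such that every nonzero polynomial $p$ of degree at most $k$ satisfies*
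$$|\{y\in D:|p(y)|\le\tau\sup_D|p|\}|<\theta|D|.$$
*In particular, $\sup_D|p|\le\tau^{-1}\sup_F|p|$ if $F\subset D$ and $|F|\ge\theta|D|$. The same holds for $V_m$-valued polynomials.*

*Proof.* Rescale to unit balls. If the claim failed, a limit of normalized counterexamples would be a nonzero polynomial vanishing on a set of positive measure. ∎

Let $\mathcal K$ be the space of $V_m$-valued polynomials $P$ of degree at most $m$ such that
$$(P(y)-P(z))[z-y]=0\quad\text{for all }y,z.$$
It contains the constants and is invariant under translations and dilations. For $P\in\mathcal K$, the function $P(\cdot)[\xi]$ is constant on each line of direction $\xi$. For $m=1$, $\mathcal K$ is the space of rigid displacements.

Fix $u\in C_c^1(\mathbb R^n;V_m)$ and put $\xi_{yz}=(z-y)/|z-y|$. Call two distinct points $y,z$ *$s$-compatible* if
$$|(u(y)-u(z))[\xi_{yz}]|\le s.$$
This relation is symmetric.

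**Lemma 7.** *There are $\gamma\in(0,1)$ and $C_0\ge1$ with the following property. Let $B$ be a ball, $s>0$, and*
$$G=\{y\in B:\ |\{z\in B: y,z\text{ are not $s$-compatible}\}|\le\gamma|B|\}.$$
*If $|G|\ge|B|/2$, then some $P\in\mathcal K$ satisfies $|u-P|\le C_0s$ on $G$.*

*Proof.* We may assume that $B$ is the unit ball. Let $p_1,\dots,p_N$ be a basis of the scalar polynomials of degree at most $m$, and set $\gamma=1/(8N)$.

The polynomial $\det(p_j(z_k))$ on $B^N$ is nonzero. By Lemma 6 there are $z_1,\dots,z_N\in G$ at which its modulus is at least $c>0$. The associated Lagrange polynomials $\lambda_k$ therefore have bounded coefficients. Let $\bar\lambda_k\in V_m$ be the homogeneous part of degree $m$ of $\lambda_k$. Comparing the parts of degree $m$ in $z$ in the identity $u(y)[z-y]=\sum_ku(y)[z_k-y]\,\lambda_k(z)$ gives
$$u(y)=\sum_ku(y)[z_k-y]\,\bar\lambda_k.$$
Define $q(y)=\sum_ku(z_k)[z_k-y]\,\bar\lambda_k$, a polynomial of degree at most $m$. Let $H$ be the set of points of $B$ compatible with every $z_k$. Then $|H|\ge\frac78|B|$, and $|u-q|\le Cs$ on $H$.

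For $y\in G$, the set $H_y$ of points of $H$ compatible with $y$ has measure at least $\frac34|B|$. We have
$$|(q(y)-q(z))[z-y]|\le Cs\qquad(y\in G\cap H,\ z\in H_y).$$
Since $|G\cap H|\ge\frac38|B|$, Lemma 6 extends this bound to $B\times B$. The linear map sending $q$ to the polynomial $(q(y)-q(z))[z-y]$ acts on a finite-dimensional space and has kernel $\mathcal K$. Hence $\sup_B|q-P|\le Cs$ for some $P\in\mathcal K$.

Thus $v=u-P$ satisfies $|v|\le Cs$ on $H$. For $y\in G$ and $z\in H_y$,
$$|v(y)[z-y]|\le|v(z)[z-y]|+2^ms\le Cs.$$
By Lemma 6 the polynomial $z\mapsto v(y)[z-y]$ is bounded by $Cs$ on $B$. Its part of degree $m$ is $v(y)$, so $|v(y)|\le Cs$. ∎

Set $\delta=4^{-n-2}\gamma$. Define the oscillation of $u$ on a ball $B$ by
$$d(B)=\min\{s\ge0:\ |\{y\in B:|u-P|>s\}|\le\delta|B|\text{ for some }P\in\mathcal K\}.$$
The minimum is attained: a minimizing sequence of polynomials is bounded by Lemma 6, and Fatou's lemma applies to a convergent subsequence. We call a minimizing $P$ *optimal for $B$*.

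## 3. A local estimate by trapped crossings

An oriented line is $L=a+\mathbb R\xi$, with $\xi\in S^{n-1}$ and $a\in\xi^\perp$. We use the measure $dL=d\mathcal H^{n-1}(a)\,d\sigma(\xi)$, and write $|\mathcal E|$ for the measure of a set $\mathcal E$ of lines. The lines meeting a ball of radius $r$ have measure $Cr^{n-1}$.

Let $L_{yz}$ be the line through $y$ with direction $\xi_{yz}$. Polar coordinates and Fubini's theorem give, for $F\ge0$,
$$\iint F(y,z)\,dy\,dz=\int\iint_{h<h'}F(a+h\xi,a+h'\xi)(h'-h)^{n-1}\,dh\,dh'\,dL.\tag{2}$$
On $L$ put $g_L(y)=u(y)[\xi]$. Its derivative along $L$ is $g_L'=\mathbb Du[\xi]$.

Let $B=B(x,r)$ and $B^+=B(x,R)$, with $R\ge2r$. For $L$ meeting $B$ and $t\in\mathbb R$, call $(L,t)$ *trapped* if there are $p,q\in L\cap B^+$ such that $L\cap B$ lies between $p$ and $q$, and
$$(g_L(p)-t)(g_L(q)-t)>0.$$
This is an open condition. Define
$$T(L,t)=r^{-2}\,\mathcal H^1(B\cap\{g_L>t\})\,\mathcal H^1(B\cap\{g_L<t\})$$
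if $(L,t)$ is trapped, and $T(L,t)=0$ otherwise.

Let $\mathcal I(L,t)$ be the family of bounded components of $\{g_L\ne t\}\subset L$. We claim that
$$T(L,t)\le4\sum_{\substack{I\in\mathcal I(L,t)\\ \partial I\cap B\neq\emptyset,\ |I|\le2R}}\min\{1,|I|/r\}.\tag{3}$$
Indeed, suppose that $T(L,t)>0$ and, by symmetry, that $g_L(p),g_L(q)<t$. A component $I$ of $\{g_L>t\}$ that meets $B$ lies between $p$ and $q$, so $|I|\le2R$. It has an endpoint in $B$, because $L\cap B$ also meets $\{g_L<t\}$. Now use $|I\cap B|\le\min\{2r,|I|\}$, and bound the other factor in $T$ by $2r$.

**Lemma 8.** *There are $\Lambda\ge1$, $\eta>0$ and $C$ with the following property. Let $B,B^+$ be as above. Suppose that $P^+\in\mathcal K$ and $d^+\ge0$ satisfy*
$$|B^+\cap\{|u-P^+|>d^+\}|\le\delta|B^+|,\qquad |B\cap\{|u-P^+|>\Lambda d^+\}|>\delta|B|.\tag{4}$$
*Then, for every measurable set of lines $\mathcal E$ with $|\mathcal E|\le\eta r^{n-1}$,*
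$$d(B)\le Cr^{1-n}\int_{L\notin\mathcal E}\int_{\mathbb R}T(L,t)\,dt\,dL.$$

*Proof.* Write $d=d(B)$, which we may assume positive. Let $P$ be optimal for $B$, put $s=d/(2C_0)$, and let $G$ be as in Lemma 7. Then
$$|B\setminus G|>\delta|B|,$$
since otherwise Lemma 7 would give $d(B)\le d/2$.

*Step 1: many good pairs.* For $y\in B$, call $\xi\in S^{n-1}$ *bad* if $|u-P^+|>d^+$ at every point of the ray $y+\mathbb R_+\xi$ that lies in $B^+\setminus B$. That part of the ray has length at least $R/2$. Polar coordinates at $y$ and (4) give
$$\sigma(\text{bad directions})\,\frac{(R/2)^n}{n}\le\delta|B^+|.$$
Since $B\subset B(y,2r)$, the points $z\in B$ for which $\xi_{yz}$ or $-\xi_{yz}$ is bad have measure at most $2\cdot4^n\delta|B|$.

Let $\Pi_0$ be the set of pairs $(y,z)\in(B\setminus G)\times B$ such that

- $y,z$ are not $s$-compatible;
- $|u(z)-P(z)|\le d$;
- neither $\xi_{yz}$ nor $-\xi_{yz}$ is bad for $y$.

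For each $y\in B\setminus G$, the admissible $z$ have measure at least $(\gamma-\delta-2\cdot4^n\delta)|B|\ge\gamma|B|/2$. Hence
$$|\Pi_0|\ge4\theta|B|^2,\qquad\theta=\gamma\delta/8.$$
By (2), the pairs in $B\times B$ with $L_{yz}\in\mathcal E$ have measure at most $(2r)^{n+1}|\mathcal E|$. Choose $\eta$ so that this is at most $\theta|B|^2$. Removing these pairs from $\Pi_0$ leaves a set $\Pi_1$ with $|\Pi_1|\ge3\theta|B|^2$.

Let $(y,z)\in\Pi_1$ and $L=L_{yz}$, and let $c_L$ be the constant value of $P^+[\xi_{yz}]$ on $L$. By the third condition there are $p,q\in L\cap B^+$, on opposite sides of $L\cap B$, at which $|g_L-c_L|\le d^+$. Therefore
$$(L,t)\text{ is trapped whenever }|t-c_L|>d^+.\tag{5}$$
Let $J(y,z)$ be the set of $t$ strictly between $g_L(y)$ and $g_L(z)$ with $|t-c_L|>d^+$. Recall that $|g_L(y)-g_L(z)|>s$.

*Step 2: there is $\Pi\subset\Pi_1$ with $|\Pi|\ge2\theta|B|^2$ on which $|J(y,z)|\ge s/2$.*

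If $d^+\le s/4$, take $\Pi=\Pi_1$. Suppose that $d^+>s/4$, so that $d<8C_0d^+$. By (4) and the optimality of $P$, some point of $B$ satisfies both $|u-P^+|>\Lambda d^+$ and $|u-P|\le d$. Thus $A=P-P^+$ satisfies
$$\sup_B|A|\ge(\Lambda-8C_0)d^+.$$
The linear map sending $A$ to the polynomial $A(z)[z-y]$ is injective. By finite dimensionality and scaling,
$$\sup_{(y,z)\in B\times B}|A(z)[z-y]|\ge c\,r^m(\Lambda-8C_0)d^+.$$
Also $|A(z)[z-y]|\le(2r)^m|A(z)[\xi_{yz}]|$. By Lemma 6 we can therefore fix $\Lambda$, depending only on $n$ and $m$, so large that
$$|A(z)[\xi_{yz}]|>(8C_0+5)d^+$$
outside a set of pairs of measure at most $\theta|B|^2$. Remove that set from $\Pi_1$ to obtain $\Pi$. For $(y,z)\in\Pi$,
$$|g_L(z)-c_L|\ge|A(z)[\xi_{yz}]|-d>5d^+>d^++s.$$
So every $t$ within distance $s$ of $g_L(z)$ satisfies $|t-c_L|>d^+$, and $|J(y,z)|\ge s$.

*Step 3.* If $t\in J(y,z)$, then $(L_{yz},t)$ is trapped by (5), and $g_L-t$ has opposite signs at $y$ and $z$. By (2),
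$$\theta s|B|^2\le\iint_\Pi|J(y,z)|\,dy\,dz\le(2r)^{n-1}r^2\int_{L\notin\mathcal E}\int_{\mathbb R}T(L,t)\,dt\,dL.$$
Since $s=d/(2C_0)$, this is the assertion. ∎

## 4. Proof of Theorem 3

In Steps 1–3 we assume that $\mu$ is finitely supported.

**Step 1: stopping radii.** Fix an atom $x$. Choose $r_0\in2^{\mathbb Z}$ with $|\operatorname{supp}u|\le\delta|B(x,r_0)|$, and put $P_0=0$ and $d_0=0$. Given $r_i,P_i,d_i$, let $r_{i+1}$ be the largest $r\in2^{\mathbb Z}$ with $r<r_i$ and
$$|B(x,r)\cap\{|u-P_i|>\Lambda d_i\}|>\delta|B(x,r)|.\tag{6}$$
If there is none, stop. Otherwise put $d_{i+1}=d(B(x,r_{i+1}))$, and let $P_{i+1}$ be optimal for this ball.

Inequality (6) fails for $r=r_i$, so by maximality it fails for $r=2r_{i+1}$. Hence $|P_{i+1}-P_i|\le\Lambda d_i+d_{i+1}$ on a subset of $B(x,r_{i+1})$ of relative measure at least $1-(2^n+1)\delta\ge\frac12$. By Lemma 6,
$$|P_{i+1}(x)-P_i(x)|\le C(d_i+d_{i+1}).$$

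If the process stops at $i$, then $|u(x)-P_i(x)|\le\Lambda d_i$ by continuity. If it never stops, put $o_i=\sup_{B(x,r_i)}|u-u(x)|$, which tends to $0$. Constants belong to $\mathcal K$, so $d_i\le o_i$. Thus $|P_i-u(x)|\le2o_i$ on half of $B(x,r_i)$, and $P_i(x)\to u(x)$ by Lemma 6. In both cases
$$|u(x)|\le C\sum_{i\ge1}d_i.\tag{7}$$

Index all these steps, for all atoms, by $\alpha=(x,i)$ with $i\ge1$. Write
$$r_\alpha=r_i,\quad R_\alpha=r_{i-1},\quad B_\alpha=B(x,r_\alpha),\quad \omega_\alpha=\mu(\{x\})\,r_\alpha^{1-n}.$$
The balls $B_\alpha$ and $B(x,R_\alpha)$ satisfy (4) with $P^+=P_{i-1}$ and $d^+=d_{i-1}$. Let $T_\alpha$ be the corresponding function $T$.

**Step 2: overloaded lines.** Put
$$\mathcal N(\alpha)=\{\beta:\ B_\beta\cap B_\alpha\ne\emptyset,\ r_\beta\le r_\alpha<R_\beta\},\qquad W_\alpha(L)=\sum_{\substack{\beta\in\mathcal N(\alpha)\\ L\cap B_\beta\ne\emptyset}}\omega_\beta.$$
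For a fixed atom the intervals $[r_i,r_{i-1})$ are disjoint. So each atom is the centre of at most one $\beta\in\mathcal N(\alpha)$, and all these centres lie in $2B_\alpha$. Consequently
$$\int W_\alpha\,dL=C\sum_{\beta\in\mathcal N(\alpha)}\omega_\beta r_\beta^{n-1}\le C\mu(2B_\alpha).$$
By Chebyshev's inequality there is $C_1=C_1(n,m)$ such that
$$\mathcal E_\alpha=\{L:\ W_\alpha(L)>C_1r_\alpha^{1-n}\mu(2B_\alpha)\}$$
has measure at most $\eta r_\alpha^{n-1}$. Since $2B_\alpha\subset B(z,3r_\alpha)$ for $z\in B_\alpha$,
$$W_\alpha(L)\le C\,M\mu(z)\qquad(L\notin\mathcal E_\alpha,\ z\in B_\alpha).\tag{8}$$
Lemma 8 and (7) now give
$$\int|u|\,d\mu\le C\iint\sum_{\alpha:\,L\notin\mathcal E_\alpha}\omega_\alpha T_\alpha(L,t)\,dt\,dL.\tag{9}$$

**Step 3: counting.** Fix $L$, $t$, an interval $I\in\mathcal I(L,t)$ and an endpoint $z$ of $I$. Let
$$\mathcal A=\{\alpha:\ z\in B_\alpha,\ |I|\le2R_\alpha,\ L\notin\mathcal E_\alpha\}.$$
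We claim that
$$\sum_{\alpha\in\mathcal A}\omega_\alpha\min\{1,|I|/r_\alpha\}\le C\,M\mu(z).\tag{10}$$

First consider the indices with $|I|\le2r_\alpha$. Those with a given radius $\rho$ have distinct centres, all in $B(z,\rho)$. Their total contribution is at most
$$\sum_{\rho\in2^{\mathbb Z},\ \rho\ge|I|/2}\frac{|I|}{\rho}\,\rho^{1-n}\mu(B(z,\rho))\le4M\mu(z).$$

The remaining indices satisfy $r_\alpha<|I|/2\le R_\alpha$. If there are any, choose one, $\alpha$, with the largest radius. Every remaining index $\beta$ then satisfies
$$r_\beta\le r_\alpha<|I|/2\le R_\beta,\qquad z\in L\cap B_\alpha\cap B_\beta.$$
So their weights sum to at most $W_\alpha(L)$, and (8) proves (10).

Each point with $g_L(z)=t$ is an endpoint of at most two intervals of $\mathcal I(L,t)$. By (3) and (10), the integrand in (9) is at most
$$C\sum_{z\in L:\ g_L(z)=t}M\mu(z).$$
The one-dimensional area formula and Fubini's theorem yield
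$$\int|u|\,d\mu\le C\int\int_L|g_L'|\,M\mu\,d\mathcal H^1\,dL\le C\int|\mathbb Du|\,M\mu\,dx.$$

**Step 4: general measures.** We may restrict $\mu$ to $\operatorname{supp}u$. Partition $\mathbb R^n$ into cubes of diameter $h$, and form $\mu_h$ by moving the mass of each cube to its centre. Then $\int|u|\,d\mu_h\to\int|u|\,d\mu$ as $h\to0$. Treating radii $r\ge h$ and $r<h$ separately gives
$$M\mu_h(z)\le2^{n-1}M\mu(z)+\int_{B(z,h)}|x-z|^{1-n}\,d\mu_h(x).$$
The last term has $L^1$ norm $Ch\,\mu(\mathbb R^n)$, and $\mathbb Du$ is bounded. Letting $h\to0$ proves (1). ∎

### Proof of Corollary 4

First let $A=A_1\partial_1+A_2\partial_2$. We use Kronecker's theorem on matrix pencils [G, Chapter XII]. After real changes of bases in the source and target, $\zeta_1A_1+\zeta_2A_2$ is a direct sum of

- a square pencil,
- blocks of size $j\times(j+1)$, and
- blocks of size $(j+1)\times j$, with $\zeta_1$ on the diagonal, $\zeta_2$ just below it, and zeros elsewhere.

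Here $j\ge0$. Injectivity excludes blocks of the second kind. It also excludes the square part, whose determinant would have a zero in $\mathbb C^2\setminus\{0\}$. A block of the third kind is a zero row if $j=0$. If $j\geq1$, it is the symbol of $\mathbb D$ on $V_{j-1}$ in the monomial bases. Apply Theorem 3 to each block.

For order $k\ge2$, put $U=\nabla^{k-1}u$. Write $Au=\tilde AU$, where $\tilde A$ is a first-order operator on vector-valued symmetric $(k-1)$-tensors. Adjoin to $\tilde A$ the expressions
$$\partial_jU_{i\,i_2\dots i_{k-1}}-\partial_iU_{j\,i_2\dots i_{k-1}},$$
which vanish on $\nabla^{k-1}u$. For $\zeta\in\mathbb C^2\setminus\{0\}$, their symbols annihilate only tensors of the form $v\otimes\zeta^{\otimes(k-1)}$. On such a tensor $\tilde A(\zeta)$ gives $A(\zeta)v$. So the enlarged first-order operator is $\mathbb C$-elliptic, and the first case applies. ∎

## 5. Scalar majorants

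We use the standard identity
$$\int_0^sf^*=\inf_{\lambda>0}\Big(\lambda s+\int(f-\lambda)_+\Big),\qquad f\ge0.\tag{11}$$
We also use that a linear operator $S$ bounded on $L^1$ and $L^\infty$ satisfies $|SF|\prec C|F|$.

Let $0\le f\in L^1(\mathbb R^n)$. Call a family of numbers $a_Q\ge0$, indexed by dyadic cubes, *$f$-packed* if
$$\sum_{Q\in\mathcal F}a_Q\le\int_{\bigcup_{Q\in\mathcal F}Q}f\quad\text{for every family }\mathcal F\text{ of dyadic cubes}.$$
Write $\ell(Q)$ for the side length of $Q$.

**Lemma 9.** *Let $(a_Q)$ be $f$-packed and $\kappa\ge1$. Suppose that a ball $B'$ contains $(\kappa+2)Q$ whenever $a_Q>0$. Then there is $w\in W^{1,1}(\mathbb R^n)$, vanishing outside $B'$, with*
$$\sum_Qa_Q\ell(Q)^{1-n}\chi_{\kappa Q}\le w,\qquad|\nabla w|\prec C(n,\kappa)f.$$
*If only finitely many $a_Q$ are nonzero, then $w$ is continuous and the first inequality holds everywhere.*

*Proof.* For $j\in\mathbb Z$ let $\mathcal Q_j=\{Q:2^{j-1}<a_Q/|Q|\le2^j\}$. Let $O_j$ be the union of the interiors of the cubes $(\kappa+2)Q$ with $Q\in\mathcal Q_j$.

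If $Q\in\mathcal Q_j$ and $x\in\kappa Q$, then $\ell(Q)\le\operatorname{dist}(x,O_j^c)$. A point lies in $\kappa Q$ for boundedly many $Q$ of each size. Summing a geometric series gives
$$\sum_Qa_Q\ell(Q)^{1-n}\chi_{\kappa Q}(x)\le C\sum_j2^j\operatorname{dist}(x,O_j^c)=:w(x).$$
Since $O_j\subset B'$ and $\sum_j2^j|O_j|\le C\sum_Qa_Q\le C\|f\|_1$, the series converges in $W^{1,1}$. Moreover $|\nabla w|\le Ch$, where $h=\sum_j2^j\chi_{O_j}$.

Fix $\lambda>0$ and let $\mathcal F=\{Q:a_Q>\lambda|Q|/2\}$. Packing gives
$$\sum_{\mathcal F}a_Q\le\int(f-\lambda/4)_++\frac\lambda4\sum_{\mathcal F}|Q|\le\int(f-\lambda/4)_++\frac12\sum_{\mathcal F}a_Q.$$
The last sum is finite and can be absorbed. Hence
$$\int(h-2\lambda)_+\le\sum_{2^j>\lambda}2^j|O_j|\le C\sum_{\mathcal F}a_Q\le C\int(f-\lambda/4)_+.$$
By (11), $h\prec Cf$. ∎

### Proof of Theorem 1(a)

First let $u\in C_c^1(B;\mathbb R^n)$, where $B$ has radius $\rho$, and put $f=|\varepsilon u|$. Let $\mathcal D$ be the family of dyadic cubes that meet $B$ and have side at most $4\rho$. Fix a finite set $F\subset\{u\ne0\}$. Let $\mathcal C\subset\mathbb R^F$ consist of the vectors $v$ satisfying
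$$v(x)\le\sum_{Q\in\mathcal D}a_Q\ell(Q)^{1-n}\chi_{3Q}(x)\qquad(x\in F)$$
for some finitely supported $f$-packed family $(a_Q)$. The set $\mathcal C$ is convex, and it is stable under decreasing coordinates.

Let $\mu\ge0$ be a measure on $F$. For $z\in B$, only radii at most $2\rho$ matter in $M\mu(z)$. Hence
$$M\mu(z)\le2^{n-1}\sup_{z\in Q\in\mathcal D}\ell(Q)^{1-n}\mu(3Q).$$
Restrict this supremum to the finitely many cubes with $\ell(Q)\ge2^{-k}$. Partition $B$ into measurable sets $E_Q\subset Q$ on which $Q$ attains the restricted supremum. The numbers $a_Q=\int_{E_Q}f$ are $f$-packed. Letting $k\to\infty$ and using Theorem 3, we get
$$\sup_{v\in\mathcal C}\int v\,d\mu\ge2^{1-n}\int f\,M\mu\ge c\int|u|\,d\mu,\qquad c=c(n)>0.$$

A linear functional that is bounded above on $\mathcal C$ has nonnegative coefficients, so it is integration against such a $\mu$. By the separation theorem, the restriction of $c|u|$ to $F$ lies in $\overline{\mathcal C}$. Since $|u|>0$ on $F$, the restriction of $\frac c2|u|$ lies in $\mathcal C$. Lemma 9 now gives a continuous $w_F\ge0$, vanishing outside $CB$, with
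$$|u|\le w_F\ \text{ on }F,\qquad|\nabla w_F|\prec Cf.$$
In particular, $w_F$ has Lipschitz constant at most $C\|f\|_\infty$.

Let $F$ increase to a dense subset of $\{u\neq0\}$. A subsequence of the $w_F$ converges uniformly to some $w\ge|u|$, and the gradients converge weakly in $L^1$. The set $\{\Phi\in L^1:|\Phi|\prec Cf\}$ is convex and closed, hence weakly closed. So $|\nabla w|\prec Cf$.

For general $u$, take mollifications $u_k\in C_c^1(2B;\mathbb R^n)$. They satisfy $|\varepsilon u_k|\prec|\varepsilon u|$. Their majorants $w_k$ are supported in a fixed ball and satisfy $|\nabla w_k|\prec C|\varepsilon u|$, so the gradients are uniformly integrable. By the Rellich and Dunford–Pettis theorems, a subsequence converges in $L^1$, with gradients converging weakly in $L^1$. The limit has the required properties. ∎

### Proof of Theorem 1(b)

We use the representation formula of [BC, Lemma 3.3]. For a cube $D$ and $u\in E^1L^1(D)$,
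$$u=R_Du+\mathscr L_D(\varepsilon u)\quad\text{in }D.$$
Here $R_Du$ is a rigid displacement with $\|R_Du\|_{L^\infty(D)}\le C|D|^{-1}\|u\|_{L^1(D)}$. The linear operator $\mathscr L_D$ has norm at most $C\ell(D)$ on $L^1(D)$ and on $L^\infty(D)$.

Let $\mathcal W$ be a Whitney decomposition of $\Omega$ into closed dyadic cubes. The cubes $Q^*=\frac98Q\subset\Omega$ have bounded overlap. Let $(\varphi_Q)$ be a subordinate smooth partition of unity with $|\nabla\varphi_Q|\le C/\ell(Q)$. Put $P_Q=R_{Q^*}u$ and $P=P_{Q_0}$, where $Q_0$ contains the John centre $x_0$. The bound for $P$ follows because $P$ is affine. In $\Omega$ we have $u-P=v_1+v_2$, where
$$v_1=\sum_{Q\in\mathcal W}\varphi_Q(u-P_Q),\qquad v_2=\sum_{Q\in\mathcal W}\varphi_Q(P_Q-P).$$

The first series, with its terms extended by zero, converges absolutely in $E^1L^1(\mathbb R^n)$. With $\odot$ denoting the symmetric tensor product,
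$$\varepsilon v_1=\chi_\Omega\,\varepsilon u+\sum_Q\nabla\varphi_Q\odot\mathscr L_{Q^*}(\varepsilon u).$$
The right side is the image of $\varepsilon u$ under a linear operator bounded on $L^1$ and $L^\infty$. So $|\varepsilon v_1|\prec C|\varepsilon u|\chi_\Omega$, and part (a) gives a suitable majorant $w_1$ of $|v_1|$.

For $Q\in\mathcal W$, follow the John curve from the centre $x_Q$ of $Q$. If it meets $Q'\in\mathcal W$, then $\operatorname{dist}(x_Q,Q')\le C\ell(Q')$, and hence also $\ell(Q)\le C\ell(Q')$. Thus there is a chain of distinct Whitney cubes $Q_0,\dots,Q_k=Q$, with consecutive cubes touching, such that $Q^*\subset\kappa Q_j$ for all $j$. Here $\kappa=\kappa(\Omega)$.

Put $a_Q=\int_{Q^*}|\varepsilon u|$ for $Q\in\mathcal W$. Touching cubes have comparable size, and their enlargements overlap in a set of comparable measure. Integrate $|P_{Q_j}-P_{Q_{j-1}}|\le|u-P_{Q_j}|+|u-P_{Q_{j-1}}|$ over the overlap and use Lemma 6. This gives
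$$\sup_{\kappa Q_j}|P_{Q_j}-P_{Q_{j-1}}|\le C\big(a_{Q_j}\ell(Q_j)^{1-n}+a_{Q_{j-1}}\ell(Q_{j-1})^{1-n}\big).$$
Summing along chains, we obtain
$$|v_2|\le C\sum_{Q\in\mathcal W}a_Q\ell(Q)^{1-n}\chi_{\kappa Q}.$$
The family $(a_Q)$ is $f$-packed for $f=\sum_{Q\in\mathcal W}a_Q|Q|^{-1}\chi_Q$. The linear map $|\varepsilon u|\mapsto f$ is bounded on $L^1$ and $L^\infty$, so $f\prec C|\varepsilon u|\chi_\Omega$. Lemma 9 gives a suitable majorant $w_2$ of $|v_2|$. Take $w=w_1+w_2$. ∎

### Proof of Theorem 2

Testing with $u=we_1$ gives $c_2\le c_1$, since $|\varepsilon(we_1)|\le|\nabla w|$.

Conversely, let $w$ be the majorant from Theorem 1. It is supported in a ball, and on that ball $w\le C|\cdot|^{1-n}*|\nabla w|$. The kernel may be truncated at the diameter of the ball. Hence $w\prec C'|\nabla w|$, with $C'$ depending only on $n$ and that diameter, and so $w\in W^1X$.

In case (a),
$$\mathcal Y(|u|)\le\mathcal Y(w)\le c_2\|\nabla w\|_X\le Cc_2\|\varepsilon u\|_X.$$
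In case (b), apply the same argument to $w+\|P\|_{L^\infty(\Omega)}$. This function dominates $|u|$, and its $W^1X(\Omega)$ norm is at most $C\|u\|_{E^1X(\Omega)}$. Here we use $\|1\|_{X(\Omega)}\|u\|_{L^1(\Omega)}\le|\Omega|\,\|u\|_{X(\Omega)}$. ∎

**Remark.** Theorem 1(a) also recovers the zero-boundary part of [BC, Theorem 8.1] on any open set $\Omega$ of finite measure. Let $u$ have bounded support and vanish outside $\Omega$. By the Pólya–Szegő principle, $\phi(s)=-s^{1-1/n}(w^*)'(s)$ satisfies $\phi\prec C|\varepsilon u|$. Therefore
$$u^*(s)\le w^*(s)\le\int_s^{|\Omega|}\phi(\tau)\tau^{-1+1/n}\,d\tau+C|\Omega|^{-1+1/n}\|\varepsilon u\|_{L^1},\qquad 0<s<|\Omega|.$$
The Hardy inequality in that theorem (see also [BC, Remark 8.2]) then gives the embedding.

## 6. Proof of Theorem 5

The statement is local. After multiplying by a cut-off function, we may assume that $u\in BD(\mathbb R^n)$ has compact support. Put $\nu=|Eu|$ and
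$$\Theta=\{x:\limsup_{r\to0}r^{1-n}\nu(B(x,r))>0\}.$$
We use two known facts.

- $\mathcal H^{n-1}(\Theta\setminus J_u)=0$ ([K]; [ACD, Proposition 3.5]).
- For each ball $B$ of radius $r$ there is a rigid displacement $P_B$ with $\int_B|u-P_B|\le Cr\,\nu(B)$ (the Poincaré inequality in $BD$; [T, Chapter II]).

By the first fact, it suffices to show that $\mathcal H^{n-1}(S_u\setminus\Theta)=0$. Let $r_k=2^{-k}$, let $\rho_k$ be the standard radial mollifier supported in $B(0,r_k)$, and put $u_k=u*\rho_k$.

**Step 1: reduction to the convergence of $u_k(x)$.** Let $x\notin\Theta$, $B_k=B(x,r_k)$ and $P_k=P_{B_k}$. The mean of $|u-P_k|$ over $B_k$ tends to $0$. Hence $\sup_{B_k}|P_k-P_{k-1}|\to0$, and
$$r_k|\nabla P_k|\le\tfrac12r_{k-1}|\nabla P_{k-1}|+o(1).$$
So $r_k|\nabla P_k|\to0$. It follows that the mean of $|u-P_k(x)|$ over $B_k$ tends to $0$, and that $u_k(x)-P_k(x)\to0$. Thus $x\notin S_u$ whenever $u_k(x)$ converges.

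It remains to show that the Borel set
$$Z=\{x\notin\Theta:\ o(x)>0\},\qquad o(x)=\limsup_{i,j\to\infty}|u_i(x)-u_j(x)|,$$
is $\mathcal H^{n-1}$-null.

**Step 2: a maximal inequality.** Let $\mu$ be a finite measure with $M\mu\le1$. We claim that every compactly supported $v\in BD(\mathbb R^n)$ satisfies
$$\int\sup_{j\ge1}|v*\rho_j|\,d\mu\le C|Ev|(\mathbb R^n).\tag{12}$$
By mollification and Fatou's lemma we may assume $v\in C_c^1$. Let $x\mapsto j(x)$ be Borel with finitely many values, and let $\mu'$ be the measure with density $y\mapsto\int\rho_{j(x)}(x-y)\,d\mu(x)$. If $|x-z|\ge2r$, then
$$\int_{B(z,r)}\rho_j(x-y)\,dy\le Cr^n|x-z|^{-n}\quad\text{for every }j,$$
because the integral vanishes unless $r_j\ge|x-z|/2$. Therefore
$$\mu'(B(z,r))\le\mu(B(z,2r))+Cr^n\int_{|x-z|\ge2r}|x-z|^{-n}\,d\mu(x)\le Cr^{n-1}.$$
By Theorem 3,
$$\int|v*\rho_{j(x)}(x)|\,d\mu(x)\le\int|v|\,d\mu'\le C\|\varepsilon v\|_{L^1}.$$
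Choose $j(x)$ to attain the maximum over $1\le j\le N$, and let $N\to\infty$. This proves (12).

**Step 3: conclusion.** Suppose that $\mathcal H^{n-1}(Z)>0$. Then $Z$ contains a compact set $K$ with $0<\mathcal H^{n-1}(K)<\infty$, and $K$ supports a nonzero measure $\mu$ with $M\mu\le1$ [Mt, Theorems 8.13 and 8.8]. The upper $(n-1)$-density of $\nu$ vanishes on $K$, and $\mathcal H^{n-1}(K)$ is finite. Hence $\nu(K)=0$ [AFP, Theorem 2.56].

Let $K_t$ be the open $t$-neighbourhood of $K$. Cover $K_{r_k}$ by the balls $B(y,2r_k)$, where $y$ runs over a maximal $r_k$-separated subset of $K$. Convolution with $\rho_k$ preserves affine maps, so
$$\int_{B(y,2r_k)}|u-u_k|\le2\int_{B(y,3r_k)}|u-P_{B(y,3r_k)}|\le Cr_k\,\nu(B(y,3r_k)).$$
By bounded overlap, $\int_{K_{r_k}}|u-u_k|\le Cr_k\,\nu(K_{3r_k})$.

Choose $\psi_k\in C_c^\infty(K_{r_k})$ with $0\le\psi_k\le1$, $\psi_k=1$ near $K$, and $|\nabla\psi_k|\le C/r_k$. Then $v_k=\psi_k(u-u_k)$ satisfies
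$$|Ev_k|(\mathbb R^n)\le\nu(K_{r_k})+\nu(K_{2r_k})+\frac C{r_k}\int_{K_{r_k}}|u-u_k|\le C\nu(K_{3r_k}).$$
For $x\in K$ and $j$ large, $v_k*\rho_j(x)=u_j(x)-u_k*\rho_j(x)$. The last term converges as $j\to\infty$. Hence $o(x)\le2\sup_j|v_k*\rho_j(x)|$ on $K$, and (12) gives
$$\int o\,d\mu\le C\nu(K_{3r_k})\longrightarrow C\nu(K)=0.$$
This contradicts $o>0$ on $K$ and $\mu\ne0$. ∎
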